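# Break-up of resonant tori and local rigidity of the Kerr and Schwarzschild metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local Birkhoff conjecture for general relativity: a stationary, axisymmetric, asymptotically flat vacuum metric which is close to a Kerr metric, and which retains the resonant tori of bound timelike geodesics, is itself a Kerr metric. For any non-zero spin, it suffices to assume this near infinity. The Schwarzschild case is covered as well, by means of strong-field resonances. No first integral is assumed, and infinitely many multipole moments may vary. The proof combines a Melnikov estimate along complex orbits with a non-degeneracy property of resonances of high order.

## 1. Introduction

Geodesic motion in the Kerr spacetime is completely integrable [6]. Bound orbits fill invariant tori, and those with commensurable radial and latitudinal frequencies consist of closed orbits of the reduced system. Under a perturbation, such a resonant torus is expected to break into a Poincaré–Birkhoff chain.

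Bifurcation theorems, such as those of Boscaggin, Dambrosio and Feltrin [3], provide the closed orbits of the chain. They do not tell whether the torus has actually been destroyed. In this paper we show that every small stationary axisymmetric vacuum deformation which leaves the Kerr family destroys some resonant torus.

### 1.1. State of the art

KAM theory and Arnold diffusion for perturbed black holes were studied by Xue [26]. Closed orbits are obtained in [3] for equatorial perturbations of the Schwarzschild metric, and in [4] for spatial central force problems.

Apostolatos, Lukes-Gerakopoulos and Contopoulos [1] proposed Birkhoff chains as a gravitational-wave signature of non-Kerr objects. Their evidence is numerical, and the test rests on the expectation that no other nearby vacuum metric keeps its resonant tori. The question of whether Kerr is the only integrable isolated vacuum field is discussed in [5, 8].

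The analytic results known to us concern particular metrics or particular integrals. Carter-like constants are examined in post-Newtonian and Newtonian models in [10, 17, 25]. Killing tensors of low rank are excluded for several families in [15, 22], see also [13], and meromorphic integrals are excluded for a Zipoy–Voorhees metric in [16]. Notice that the absence of polynomial integrals, even of all degrees, does not imply that any torus breaks.

The analogous problem for billiards is the Birkhoff conjecture. Its local version, assuming the preservation of rational caustics, was proved by Avila, De Simoi and Kaloshin [2] and by Kaloshin and Sorrentino [11]. Koval [14] treated caustics near the boundary for almost every ellipse. A global result for continuous caustic collars has recently been announced [18].

### 1.2. Our contribution and plan of the paper

Our main result, Theorem 2.4, says that *among stationary axisymmetric vacuum metrics close to a given Kerr metric, the resonant tori survive only for the Kerr metrics*. Closeness is measured by the supremum norm of the Ernst potential. Every spin is allowed, including zero, extremal and over-extremal ones. For non-zero spin, only resonances with frequency ratio arbitrarily close to 1 are needed.

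In Section 2 we describe the metrics and their return maps, and we state the theorem. In Section 3 we expand a perturbation into modes, and we show that the Melnikov coefficients of surviving tori are quadratically small. Section 4 contains the main point: the resonances $(k+s)/k$, for $k\to\infty$, act on the modes as an overdetermined system of convolution equations with injective symbol. The modes which this argument leaves undetermined are detected by complex singularities. The proof is completed in Section 5.

The scheme of a quadratic Melnikov estimate followed by interpolation comes from [2, 11], and the use of poles of elliptic functions from [11, 19]. The modes are those of Chrzanowski, Cohen–Kegeles and Wald [7, 12, 23]. Lemma 3.1 is related in spirit to the separation of Teukolsky sources in [20]. The theorem is local and assumes axisymmetry. We do not settle the global problem, nor do we claim that the broken tori produce chaos.

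## 2. Vacuum ends and their bound geodesics

### 2.1. Vacuum ends close to Kerr

Given $M>0$ and $a\in\mathbb R$, we set $\sigma^2=M^2-a^2$, of any sign, and

$$u=r-M,\quad \Delta=u^2-\sigma^2,\quad D=1-y^2,\quad b=-ia,\quad \zeta=r+by,\quad \Sigma=\zeta\bar\zeta .$$

We use $w=1/(u+\sqrt\Delta)$ as a coordinate at infinity, so that $u=(w^{-1}+\sigma^2w)/2$. When variables are complex, a bar conjugates only the coefficients. With $\varrho=\sqrt{\Delta D}$ and $Z=uy$, consider

$$g=-f(dt-\omega\,d\phi)^2+f^{-1}\big[e^{2\gamma}(d\varrho^2+dZ^2)+\varrho^2d\phi^2\big].$$

Let $\chi$ be the twist potential, $\mathcal E=f+i\chi$ and $\xi=(1-\mathcal E)/(1+\mathcal E)$. The vacuum equations [9, 21] reduce to the Ernst equation $(1-|\xi|^2)\nabla^2\xi=-2\bar\xi\,\nabla\xi\cdot\nabla\xi$ in flat $\mathbb R^3$, together with quadratures for $\omega$ and $\gamma$. Their radial components are

$$\omega_r=-\frac{D\chi_y}{f^2},\qquad \gamma_r=D\,\frac{u\Delta|\xi_r|^2-uD|\xi_y|^2-2y\Delta\operatorname{Re}(\xi_r\bar\xi_y)}{(u^2-\sigma^2y^2)(1-|\xi|^2)^2}.\tag{2.1}$$

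The Kerr metric has $\xi_K=M/(u-iay)$.

Fix $r_0\ge3M$, with $r_0=3M$ if $a=0$. A *vacuum end* is a smooth solution on $\{r>r_0\}$ such that $\xi\to0$ at infinity and $\omega=\gamma=0$ on both half-axes. It is *$\varepsilon$-close to Kerr* if $\sup|\xi-\xi_K|\le\varepsilon$.

Let $P_l$ be the Legendre polynomials. For $\beta=\sum_{0\le l<n}\beta_{nl}w^nP_l(y)$ we put

$$|\beta|_\rho=\sum|\beta_{nl}|\rho^n,\qquad \|\beta\|_\rho=\sum W_{nl}|\beta_{nl}|\rho^n,\qquad W_{nl}=n(n+1)-l(l+1),$$

and we call $\mathcal X_\rho$ the Banach space defined by $\|\cdot\|_\rho$. For $\vartheta=\sum_{n\ge1}\vartheta_nw^n$ we put $[\vartheta]_\rho=\sum n|\vartheta_n|\rho^n$. We take $\rho_0$ small if $a\ne0$, and $\rho_0=0.18/M$ if $a=0$. In both cases $\{w\le\rho_0\}\subset\{r>r_0\}$.

**Lemma 2.1.** *Let $\rho\le\rho_0$. Each $\vartheta$ with $[\vartheta]_\rho$ small is the restriction to $y=1$ of $\xi-\xi_K$, for a unique solution $\xi$ near $\xi_K$ in $\mathcal X_\rho$, which depends real-analytically on $\vartheta$. A vacuum end $\varepsilon$-close to Kerr is of this form, with $[\vartheta]_{\rho_0}\to0$ as $\varepsilon\to0$. Both statements hold uniformly for parameters near $(M,a)$.*

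*Proof.* We have $P_lP_{l'}=\sum\pi_mP_m$ with $\pi_m\ge0$ and $\sum\pi_m=1$. Differentiation at $y=1$ gives $\sum\pi_mm(m+1)=l(l+1)+l'(l'+1)$. Since $W_{nl}\ge2n$, multiplication is continuous for both norms.

The operator $\Box=(w\partial_w)^2-w\partial_w+\partial_yD\partial_y$ multiplies $w^nP_l$ by $\lambda_{nl}=W_{nl}-2n$. The Ernst equation reads

$$\Box\xi=\mathcal N(\xi):=\frac{2\sigma^2w^2}{1-\sigma^2w^2}\,w\xi_w-\bar\xi\,\frac{\Box(\xi^2)-2\xi\Box\xi}{1-\xi\bar\xi}.$$

As $|\xi_K|_\rho<1$, the map $\mathcal N$ is real-analytic near $\xi_K$, from $\|\cdot\|_\rho$ to $|\cdot|_\rho$. Its values contain only terms with $l\le n-3$, for which $\lambda_{nl}\ge W_{nl}/2\ge2n$. Define a right inverse $\mathcal S$ of $\Box$ by either of the formulas

$$\lambda_{nl}\,\mathcal S(w^nP_l)=w^n(P_l-P_{n-1}),\qquad \lambda_{nl}\,\mathcal S(w^nP_l)=(w^n-\rho^{n-l-1}w^{l+1})P_l .$$

Both are bounded from $|\cdot|_\rho$ to $\|\cdot\|_\rho$. In the equation $\xi-\mathcal S\mathcal N(\xi)=\sum m_lw^{l+1}P_l$, the right-hand side prescribes the values on $y=1$ for the first choice, and those on $w=\rho$ for the second.

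We claim that $1-\mathcal S\mathcal N'(\xi_K)$ is invertible. For small $\rho$ this follows from $\mathcal N'(\xi_K)=O(\rho^2)$. For $a=0$ and $x=Mw$ we have $\xi_K=2x/(1+x^2)$ and

$$\mathcal N'(\xi_K)\beta=-\frac{14x^2-2x^4}{1-x^4}\,w\beta_w-\frac{8x^2}{(1-x^2)^2}(\bar\beta+\xi_K^2\beta).$$

For $M\rho\le0.18$, the norm of the right-hand side is at most $(0.46+0.32)|w\beta_w|_\rho$. Moreover $|w\partial_w\mathcal S\beta|_\rho\le|\beta|_\rho$. So $\mathcal S\mathcal N'(\xi_K)$ is a contraction for the norm $|w\beta_w|_\rho$, and it maps that space into $\mathcal X_\rho$. The claim follows, and the implicit function theorem solves both boundary problems.

Finally, a vacuum end is a harmonic map into the Poincaré disc. By interior estimates and interpolation, $\xi-\xi_K$ is small in every $C^m$ norm on $w=\rho_0$. Hence there is a solution near $\xi_K$ in $\mathcal X_{\rho_0}$ with the same boundary values. The hyperbolic distance between the two solutions is subharmonic and vanishes on the boundary and at infinity, so they coincide. ∎

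On the upper half-axis $\xi=m_0/Z+m_1/Z^2+\dots$, and $m_0$ is real because $\omega$ vanishes on both half-axes. A small translation in $Z$ makes $m_1$ purely imaginary. We then replace $(M,a)$ by $(m_0,\operatorname{Im}m_1/m_0)$ and apply Lemma 2.1 again. **We always use this normalization**, in which the reference Kerr metric has the mass, centre and spin of $g$. Thus $\vartheta=O(w^3)$ and $\xi-\xi_K=O(w^3)$, and $g$ is a Kerr metric if and only if $\vartheta=0$.

### 2.2. Hamiltonian formulation and the return map

Consider timelike geodesics with $p_t=-E$ and $p_\phi=L$, where $L$ belongs to a fixed open interval $I\subset(0,M)$. Put

$$\mu=1-E^2,\quad A=E(r^2+a^2)-aL,\quad T=L-aED,\quad B=A^2-\Delta(r^2-2aEL+a^2E^2).$$

Multiplying $g^{-1}(p,p)+1=0$ by $\Sigma_g=(u^2-\sigma^2y^2)e^{2\gamma}/f$, we obtain

$$J^2-\Lambda^2+a^2\mu y^2+V(r,y)=0,\qquad J^2=Dp_y^2+\frac{L^2}D,\quad \Lambda^2=\frac B\Delta-\Delta p_r^2.\tag{2.2}$$

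Here $V$ is the difference between the values of $\Sigma_g\big(1-E^2/f+f(L-E\omega)^2/(\Delta D)\big)$ for $g$ and for Kerr. Half the left-hand side of (2.2) generates the motion in Mino time $\lambda$. A dot denotes $d/d\lambda$.

For complex $y$ we write $y=(v+v^{-1})/2$ with $|v|\ge1$.

**Lemma 2.2.** *Let $\rho'<\rho\le\rho_0$ and $\eta=[\vartheta]_\rho$. The function $V$ is holomorphic in $(w,y)$ for $|wv|<\rho'$. On this set $V=V_1+V_2$, where $V_1$ is real-linear in $\vartheta$ and $|V_j|\le C|v|^2\eta^j$.*

*Proof.* Since $|P_l(y)|\le|v|^l$, we have $\xi=O(w)$ and $\xi_r,\xi_y=O(w^2)$ uniformly on this set. Integrating (2.1) from $w=0$ gives $\omega/D=O(w)$ and $\gamma/D=O(w^2)$. Thus $w^2V$ is bounded and holomorphic, and it depends analytically on $\vartheta$. For fixed $y$, the normalization gives $V=O(w)$. The maximum principle in $w$ concludes the proof. ∎

In Kerr, $\Lambda$ is constant and $\dot r^2=R:=B-\Lambda^2\Delta$. Let $\psi$ be the angle variable of this radial motion, vanishing at the pericentre, and let $2\pi\nu(\Lambda)/\Lambda$ be its period. At $E=1$ we have

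$$B=2Mr(r^2+a^2-2aL)+a^2L^2,$$

and $1/r$ oscillates between two simple turning points, one of which is $0$. Hence $1/r$ is analytic in $(\psi,\Lambda,E,L)$ up to and including $E=1$.

For $E=1$, put $r=\Lambda^2x/2M$, $\epsilon_1=2M/\Lambda$ and $\epsilon_2=2MaL/\Lambda^3$. With a prime denoting $\Lambda^{-1}d/d\lambda$,

$$x'^2=x^3-x^2+\Big(\epsilon_1^2-2\epsilon_1\epsilon_2+\frac{a^2\epsilon_1^4}{4M^2}\Big)x+\epsilon_2^2-\frac{a^2\epsilon_1^4}{4M^2}.\tag{2.3}$$

Expanding the period integral on a circle around the two small roots gives

$$\nu=1+\tfrac34(\epsilon_1-\epsilon_2)^2+\tfrac3{16}\epsilon_2^2+O(|\epsilon|^4).\tag{2.4}$$

For fixed $L$, this is $1+3M^2/\Lambda^2+O(\Lambda^{-4})$. If $a=0$, then $\nu={}_2F_1(\frac14,\frac34;1;16M^2/\Lambda^2)$, which decreases from $\infty$ to $1$ on $\Lambda>4M$. The corresponding orbits have $r>4M$, that is, $w<0.172/M$.

The angle $\varphi$ conjugate to $J$ is defined by $y=\sqrt{1-L^2/J^2}\cos\varphi$. We solve (2.2) for $\Lambda$ and use $\psi$ as time. This gives a $2\pi$-periodic Hamiltonian

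$$\mathcal K(\psi,\varphi,J)=\int^{\Lambda}\nu ,$$

whose period map $\mathcal P_{E,L}$ is the *pericentre return map*. Fix $J_0$ large if $a\neq0$, and $J_0>4M$ if $a=0$. For small $\varepsilon$, the map is defined on each annulus $J_0\le J\le J_1$ when $E$ is close enough to 1. At $E=1$, uniformly for $J\ge J_0$,

$$|d\varphi/d\psi-\nu(J)|+|dJ/d\psi|\le C\eta.\tag{2.5}$$

### 2.3. The rigidity result

**Definition 2.3.** A rational number $n/k>1$ *survives* if, for each $L\in I$, there is $J_1$ with the following property. For all $E<1$ close enough to 1, the map $\mathcal P_{E,L}$ has, in $J_0\le J\le J_1$, a non-contractible invariant circle of periodic points with rotation number $n/k$.

Below, $\nu(J_0)$ stands for the infimum over $L\in I$ of its value at $E=1$.

**Theorem 2.4.** *Let $M>0$.*

*(i) If $a\ne0$, let $r_0\ge3M$ be arbitrary, let $J_0$ be large enough, and let $\nu_0\in(1,\nu(J_0))$ be arbitrary.*

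*(ii) If $a=0$, let $r_0=3M$, let $\nu_0$ be large enough, and let $J_0>4M$ satisfy $\nu(J_0)>\nu_0$.*

*In both cases there exists $\varepsilon>0$ such that a vacuum end $\varepsilon$-close to Kerr is a Kerr metric if and only if every rational number in $(1,\nu_0)$ survives.*

**Remark 2.5.** The hypothesis follows from integrability in the continuous sense. Indeed, suppose that an annulus is foliated by invariant graphs of an area-preserving twist map. Distinct leaves have distinct rotation numbers. On the two sides of a leaf with rotation number $n/k$, the angular displacement of the $k$-th iterate is therefore larger, respectively smaller, than $2\pi n$. By continuity, that leaf consists of periodic points. Thus Kerr is also locally unique among vacuum ends whose bound orbits are continuously foliated by such tori. ◁

## 3. Reduction to a linear problem

On a Kerr torus, let $(\psi,\varphi)$ now be angles which evolve linearly in $\lambda$. For $E=1$ they agree with the previous ones. If $\dot\varphi/\dot\psi=n/k$, with $n$ and $k$ not necessarily coprime, let $\langle U\rangle_{n,k}$ be the mean of $Ue^{i(n\psi-k\varphi)}$. We write $U\simeq U'$ if $U-U'$ is a total $\lambda$-derivative. Such functions have the same coefficients $\langle\cdot\rangle_{n,k}$.

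### 3.1. Multipolar modes

For $l\ge2$, put $\kappa=l(l+1)$ and let $\hat P_l=v^l+\dots$ be the normalized Legendre polynomial. Define

$$Q_l=w^{l+1}{}_2F_1(\tfrac12,l+1;l+\tfrac32;\sigma^2w^2),\qquad F_l=\frac{\Delta^2Q_l''}{\kappa(\kappa-2)},\qquad S_l=\frac{l^2D^2\hat P_l''}{\kappa(\kappa-2)} .$$

Here primes are derivatives in $r$ or $y$. Legendre's equation gives

$$F_l''=Q_l,\quad \kappa F_l'=\Delta Q_l',\quad \Delta F_l''-2uF_l'=(\kappa-2)F_l,\quad S_l''=l^2\hat P_l .$$

The function $\Phi=F_lS_l$ satisfies

$$\Delta\Phi_{rr}-2u\Phi_r+D\Phi_{yy}+2y\Phi_y=0,\tag{3.1}$$

which is the stationary axisymmetric Teukolsky equation of spin $-2$ for $\Phi/D$.

By [7, 12, 23], the radiation-gauge operator, written out in [27, (38)], maps solutions of that equation to solutions of the linearized vacuum equations. Set

$$X=p_r-\frac A\Delta,\quad Y=p_y-\frac{iT}D,\quad \Xi=bX-Y,\quad \mathcal V=X\partial_y-Y\partial_r ,$$

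where $X,Y$ are treated as constants in powers of $\mathcal V$. In the Kinnersley tetrad, $l\cdot p=X$ and $m\cdot p=-\sqrt D\,Y/(\sqrt2\,\bar\zeta)$. Contracting the operator with $p$ shows that, for every $c\in\mathbb C$, a linearized vacuum solution $h$ is defined by $\Sigma h(p,p)=-M\operatorname{Re}(cG_l)$, where

$$G_l=\frac{\zeta\mathcal V^2\Phi-2\Xi\,\mathcal V\Phi}{\bar\zeta}+\frac{2\zeta}{\bar\zeta^2}XY(\Phi_y-b\Phi_r).\tag{3.2}$$

It is smooth on the axis, since $D^2$ divides $S_l$ and $DY$ is smooth. The denominators can be removed.

**Lemma 3.1.** *Let $\widetilde{\mathcal V}=\mathcal V+E(\partial_y-b\partial_r)$. Then*

$$MG_l\simeq\mathcal G_l:=\zeta\big[\widetilde{\mathcal V}^2+\mu(\partial_y-b\partial_r)^2\big]\Phi-M\mathcal V^2\Phi-2\Xi\,\widetilde{\mathcal V}\Phi .$$

*Proof.* The geodesic equations are

$$\dot r=\Delta X+A,\quad \dot y=DY+iT,\quad \dot X=-uX^2-2ErX-r,\quad \dot Y=yY^2+2bEyY+b^2y .$$

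From $\Delta X^2+2AX+DY^2+2iTY+\Sigma=0$, $A+aT=E\Sigma$ and $a^2D-\Delta=2Mr-\Sigma$ we get

$$\begin{aligned}\Xi(\dot r-b\dot y)&=2MrXY-\Sigma\big(XY+E(bX+Y)+b\big),\\ 2b\,\Xi\dot r&=\Delta\Xi^2+2MrY^2-\Sigma(Y^2+2bEY+b^2),\\ -2\Xi\dot y&=D\Xi^2+2MrX^2-\Sigma(X^2+2EX+1).\end{aligned}$$

We substitute these identities, with $2r=\zeta+\bar\zeta$, into

$$MG_l-\mathcal G_l-2\frac d{d\lambda}\frac{\Xi(b\Phi_r-\Phi_y)}{\bar\zeta}.$$

Collecting derivatives of $\Phi$, we obtain $-\Xi^2/\bar\zeta$ times the left-hand side of (3.1). ∎

Since $(t,\phi)\mapsto(-t,-\phi)$ is an isometry, the part of $h$ which is even in $(p_r,p_y)$ is also a solution. From now on $h$, $G_l$ and $\mathcal G_l$ denote even parts. All formulas for $\mathcal G_l$ below hold for both signs of $(p_r,p_y)$, and hence for the even part.

For a sequence $c=(c_l)_{l\ge2}$, put $|c|_\rho=\sup|c_l|\rho^l$.

**Lemma 3.2.** *Each $\vartheta=O(w^3)$ has a unique expansion*

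$$\vartheta=-\frac M{2(u-ia)^2}\sum_{l\ge2}\bar c_l\,S_l''(1)F_l .\tag{3.3}$$

*For $\rho'<\rho\le\rho_0$ we have $|c|_{\rho'}\le C[\vartheta]_\rho$ and $[\vartheta]_{\rho'}\le C|c|_\rho$. On resonant tori contained in $\{w<\rho_0\}$,*

$$\langle V_1\rangle_{n,k}=\sum_l\langle\operatorname{Re}(c_l\mathcal G_l)\rangle_{n,k}.$$

*Proof.* Multiply (3.3) by $(u-ia)^2$ and differentiate twice in $r$. It becomes Neumann's expansion in the functions $Q_l$ [24, Ch. XV], whose coefficients are contour integrals against Legendre polynomials of size $O(|w|^{-l})$. This gives the expansion and the estimates.

It remains to treat a single mode. The even tensor $h$ has the block form of $g$, so a change of $(r,y)$ puts it in Weyl form to first order. This changes $\Sigma h(p,p)$ by a total derivative.

We compute the axis data, omitting the operation $\operatorname{Re}(McS_l''(1)\,\cdot)$. The covectors dual to $\partial_t$ and $\partial_\phi$ have $(X,Y)=(-1,ia)$ and $(aD,-i(r^2+a^2))$. Thus (3.2) gives, as $y\to1$,

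$$h_{tt}=-\frac{F_l}{\bar\zeta^2},\quad h_{rr}=\frac{h_{tt}}{f^2},\quad \frac{h_{t\phi}}D=-\frac i2\,\Sigma\,\Big(\frac{F_l}{\bar\zeta^2}\Big)_r,\quad h_{\phi\phi}=O(D^2).$$

On the axis $dZ=\sqrt{fg_{rr}}\,dr$, so $Z$ is unchanged there. Also $\chi_Z=-2\lim g_{t\phi}/g_{\phi\phi}$. Hence $\delta f=F_l/\bar\zeta^2$ and $\delta\chi=iF_l/\bar\zeta^2$. Restoring the real part, we get $\delta\mathcal E=M\bar cS_l''(1)F_l/\zeta^2$, which is the term of (3.3).

A regular linearized solution is analytic and is determined by its axis data. So $h$ is gauge-equivalent to the linearization given by Lemma 2.1, and $V_1\simeq-\Sigma h(p,p)\simeq\operatorname{Re}(c\,\mathcal G_l)$ for $E<1$. The case $E=1$ follows by continuity. ∎

The function $\mathcal G_l$ is a polynomial in $(y,\dot y)$, of degree at most $l+2$ when $E=1$. Let $s_l$ be the leading coefficient of $S_l$, so that $2^{-l}s_l\to1$.

**Lemma 3.3.** *Along complex latitudinal motions, as $y\to\infty$ with $\mu y^2$ bounded,*

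$$\mathcal G_l\simeq s_l\big(Ma^2Q_l\,y^{l+2}+2Mb\,R_l\,y^{l+1}\big)+O(|y|^l),\qquad R_l=F_l'-rQ_l+\frac{r^2+a^2-aL}{l+1}\,Q_l'.$$

*Proof.* We may put $E=1$ in the radial factors. Let $\varpi=\dot y/y$ and $\tilde X=X+1$. Then $Y=-b-\varpi/y+O(y^{-2})$ and $\varpi^2+\mu b^2y^2=-\Lambda^2+O(y^{-2})$. The term of degree $l+2$ is as stated. That of degree $l+1$ is $bs_ly^{l+1}$ times

$$-\Lambda^2Q_l+2(l+1)\varpi\tilde XF_l'+(\kappa-2)\tilde X^2F_l-2M\varpi Q_l-2M(l+2)XF_l'.$$

We subtract the derivative of $bs_ly^{l+1}\big(2\tilde XF_l'-2MQ_l/(l+1)\big)$. The relations $\dot X=MX^2-r\tilde X^2$ and $\Delta\tilde X^2-2\tilde X\dot r=\Lambda^2-2Mr$, together with those for $F_l$, reduce the remainder to $2MR_l$. ∎

### 3.2. The Melnikov estimate

For fixed $s\geq1$, define $\Lambda_k$ at $E=1$ by $\nu(\Lambda_k)=(k+s)/k$, and put $\delta_k=M/(4\Lambda_k^2)$. By (2.4),

$$k/\Lambda_k^2=\tau+O(1/k),\qquad \tau=s/(3M^2).$$

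**Lemma 3.4.** *Let $L\in I$, $\rho'<\rho\le\rho_0$ and $\eta=[\vartheta]_\rho$, and let $\varepsilon$ be small.*

*(i) If $n/k$ survives and its torus lies in $\{w<\rho'\}$, then $\langle V_1\rangle_{n,k}=O(\eta^2)$. This holds for $E$ in an interval $[E_0,1]$ independent of $g$.*

*(ii) If $(k+s)/k$ survives and $k\ge k_0$, then at $E=1$*

$$|\langle V_1\rangle_{k+s,k}|\le C\eta^2(\delta_k/\rho')^k,$$

*where $C$ and $k_0$ are independent of $k$ and $g$.*

*Proof.* We start with (ii), writing $n=k+s$, $\nu=n/k$ and $\delta=\delta_k$. Choose $\rho_1\in(\rho',\rho)$ and then $H$ such that $\rho_1(1+e^{-H})^2<\rho$. By (2.3), for bounded $\operatorname{Im}\psi$,

$$w=\delta\big(2+2\cos\psi+o(1)\big).\tag{3.4}$$

Consider the unperturbed orbits $\varphi=\theta+\nu\psi$, $J=\Lambda_k$, in the two ranges

$$0\le\operatorname{Im}\psi\le H,\ \ |\operatorname{Im}\theta|\le1;\qquad\qquad \operatorname{Im}\psi=H,\ \ -1\le-\operatorname{Im}\theta\le\log(\rho_1/\delta).$$

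In both ranges $|wv|\le\rho_1(1+e^{-H})^2+o(1)$ and $|v|=O(k)$. By Lemma 2.2, in a $1/k$-neighbourhood of these orbits $V_1=O(k^C\eta)$ and, when $k^C\eta$ is small,

$$\mathcal K=\int^J\nu+\frac{\nu(J)}{2J}V_1+O(k^C\eta^2).$$

Here $C$ denotes various constants. Cauchy estimates give the same bounds for derivatives. We claim that, in the second range,

$$\mathcal M(\theta):=\int_{iH}^{iH+2\pi k}\partial_\varphi V_1(\psi,\theta+\nu\psi,\Lambda_k)\,d\psi=O(k^C\eta^2).\tag{3.5}$$

This is immediate unless $\eta$ is smaller than a fixed large negative power of $k$, which we now assume.

Consider the solution starting at $(\varphi,J)=(\theta+i\nu H,J)$ for $\psi=iH$, with $|J-\Lambda_k|\le k^{-3}$. Over a time $2\pi k$ it deviates from the unperturbed one by $O(k^C\eta)$. Since $|\nu'(\Lambda_k)|\asymp k^{-3/2}$, Rouché's theorem gives a unique $J(\theta)=\Lambda_k+O(k^C\eta)$, holomorphic in $\theta$, for which $\varphi$ increases by $2\pi n$. The corresponding increment of $J$ is a holomorphic function

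$$d(\theta)=-\frac{\nu}{2\Lambda_k}\mathcal M(\theta)+O(k^C\eta^2).$$

Letting $E\to1$ in Definition 2.3, we find a real periodic orbit of type $(n,k)$ through every initial angle. Each has a point where $d\varphi/d\psi=n/k$, so by (2.5) it stays within $O(k^C\eta)$ of $J=\Lambda_k$. Once the left-hand side of (2.5) is small, only its constant near the resonant torus is used, so the dependence on $J_0$ is immaterial.

These orbits extend through the first range to $\operatorname{Im}\psi=H$, and they remain periodic. Their initial points give a non-discrete set of zeros of $d$. Hence $d\equiv0$, which proves (3.5). The $k$-th Fourier coefficient of $\mathcal M$ is $2\pi ik^2\langle V_1\rangle_{n,k}$. Estimating it on $\operatorname{Im}\theta=-\log(\rho_1/\delta)$ proves (ii).

For (i), the same construction is made on real orbits, in the action-angle variables of Kerr. The function $d$ is analytic in $E$ on a fixed interval $[E_0,1]$. It vanishes for $E$ close to 1, and therefore on the whole interval. ∎

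## 4. Non-degeneracy of the linear problem

We say that a sequence $c$ *annihilates* a resonant torus if

$$\sum_l\langle\operatorname{Re}(c_l\mathcal G_l)\rangle_{n,k}=0$$

for every representation $n/k$ of its frequency ratio.

### 4.1. Resonances of high order

In this subsection $E=1$, $n=k+s$ and $\Lambda=\Lambda_k$. We put

$$\alpha=\sqrt\Delta,\qquad \beta=\frac{v-v^{-1}}2,\qquad q=\frac A\alpha-\frac{iT}\beta,\qquad d\Theta=\frac B{2\Delta}\frac{dw}w+\frac{L^2}{2D}\frac{dv}v,$$

$$\mathfrak a^+=\zeta(q-\alpha+ia\beta)^2-Mq^2,\qquad \mathfrak a^-=\overline{\mathfrak a^+},\qquad U=w(1-\sigma^2w^2)^{-1/2}(1-v^{-2})^{-1/2}.$$

The residue of $\tau\,d\Theta$ at $w=0$ is $s$, so $e^{-\tau\Theta}$ is single-valued.

**Lemma 4.1.** *There are numbers $\Gamma_k$, with $|\Gamma_k|^{1/k}/\delta_k\to1$, such that*

$$m^+_{k,j}=\langle\mathcal G_{k+j}\rangle_{n,k}/\Gamma_k,\qquad m^-_{k,j}=\langle\bar{\mathcal G}_{k+j}\rangle_{n,k}/\Gamma_k$$

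*vanish for $j<-2$, are $O(\epsilon^j)$ for every $\epsilon>0$ uniformly in large $k$, and converge as $k\to\infty$ to limits $m_j^\pm$. The convergence is locally uniform in $(M,a)$. For $z\ne0$,*

$$m^\pm(z):=\sum_jm_j^\pm z^j=\oint\big(U\mathfrak a^\pm+\tau^{-1}\mathfrak b^\pm\big)e^{-\tau\Theta}\Big|_{v=1/(zw)}\frac{dw}{2\pi iw}.\tag{4.1}$$

*The integral is over a small circle, and $\mathfrak b^\pm(w,v)$ are holomorphic and independent of $s$ and $L$.*

*Proof.* The vanishing follows from the degree of $\mathcal G_l$. We deform the radial cycle to a fixed small circle in $w$, and the latitudinal cycle to a fixed circle $|v|>1$. On these circles

$$\frac{\dot w}w=-i\Lambda\Big(1-\frac B{\Lambda^2\Delta}\Big)^{1/2},\qquad \frac{\dot v}v=i\Lambda\Big(1-\frac{L^2}{\Lambda^2D}\Big)^{1/2}.\tag{4.2}$$

Since $n\dot\psi=k\dot\varphi=k\Lambda$, integration gives

$$e^{i(n\psi-k\varphi)}\frac{d\psi\,d\varphi}{4\pi^2}=\Gamma_k(wv)^{-k}e^{-\tau\Theta}\big(1+O(1/k)\big)\frac{dw\,dv}{(2\pi i)^2wv}.$$

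By (4.2), $d\log(we^{i\nu\psi})=O(\delta_k/|w|)\,dw/w$. Starting from (3.4) with $\operatorname{Im}\psi$ large, we find $|we^{i\psi}|/\delta_k\to1$ on the circle. This gives the size of $\Gamma_k$.

The power series of $Q_l$ and $\hat P_l$ show that $\Phi=l^{-2}(wv)^lU_l$, where $U_l\to\alpha^2\beta^2U$ locally uniformly. Put $\ell=\log(wv)$. By (4.2) we have $\dot\ell=O(1/\Lambda)$, and

$$\alpha\beta\,\mathcal V\ell=-q-\dot\ell,\qquad \alpha\beta\,\widetilde{\mathcal V}\ell=-(q-\alpha+ia\beta)-\dot\ell .$$

So the terms of $(wv)^{-l}\mathcal G_l$ in which two derivatives fall on $(wv)^l$ are bounded, and they tend to $U\mathfrak a^+$. The other terms are $O(\Lambda^2/l)$. For $l=k+j$ they tend to $\tau^{-1}\mathfrak b^+$, because $X/\Lambda$ and $Y/\Lambda$ have limits independent of $s$ and $L$.

Choosing $|wv|=\epsilon$ on the contours gives the bound. Finally, $m_j^+$ is the coefficient of $(wv)^{-j}$ in the Laurent series of $(U\mathfrak a^++\tau^{-1}\mathfrak b^+)e^{-\tau\Theta}$. Summation gives (4.1). The proof for $m^-$ is the same. ∎

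If $a\ne0$, Lemma 3.3 shows that $m^+_{k,-2}=m^-_{k,-2}$. Hence the vector $\mathbf m(z)=\big(z^2(m^++m^-),\,z(m^+-m^-)\big)$ is entire.

**Lemma 4.2.** *As $s\ge1$ and $L\in I$ vary, the vectors $(m^+(z),m^-(z))$ span $\mathbb C^2$ for every $z\neq0$. If $a\ne0$, so do the vectors $\mathbf m(0)$.*

*Proof.* Suppose that $\gamma^+m^+(z)+\gamma^-m^-(z)=0$ for all $s$ and $L$, with $(\gamma^+,\gamma^-)\neq0$. By (4.1), this holds for all complex $L$. On the curve $v=1/(zw)$,

$$2w\frac{d\Theta}{dw}=q\bar q-\Sigma=\frac Mw+O(1)-8MaLw\big(1+O(w)\big)+L^2\big(4(a^2+z^2)w^2+O(w^4)\big).$$

Put $w=\epsilon x$. If $a^2+z^2\ne0$, choose $4(a^2+z^2)L^2=-M\epsilon^{-3}$ and $p=2$. Otherwise $a\neq0$, and we choose $8aL=\epsilon^{-2}$ and $p=1$. Up to a constant,

$$-\Theta=\frac M{2\epsilon}\Big(\frac1x+\frac{x^p}p+o(1)\Big)\qquad(\epsilon\to0).$$

On $|x|=1$, the real part of $1/x+x^p/p$ has a unique maximum, at the non-degenerate saddle point $x=1$. So, for each small $\epsilon$, the function $\Theta$ has a saddle point $w_*\sim\epsilon$ which is the unique, non-degenerate maximum of $-\operatorname{Re}\Theta$ on $|w|=|w_*|$. Letting $s\to\infty$, Laplace's method gives

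$$\gamma^+\mathfrak a^++\gamma^-\mathfrak a^-=0\quad\text{at }w_*.\tag{4.3}$$

The relation $A+aT=\Sigma$ can be written as

$$q(\alpha+ia\beta)+\bar q(\alpha-ia\beta)=2\Sigma.\tag{4.4}$$

At $w_*$ we have $q\bar q=\Sigma\ne0$. Together with $\alpha^2+a^2\beta^2=\Sigma-2Mr$, this turns (4.4) into $\Sigma(q-\alpha+ia\beta)^2=2Mrq^2$. Therefore $\mathfrak a^+=M\zeta q^2/\bar\zeta\neq0$ and $\mathfrak a^+/\mathfrak a^-=(q/\bar\zeta)^4$.

By (4.3), the quotient $q/\bar\zeta$ equals a constant $K\ne0$ for infinitely many $w_*$. Then (4.4) gives the identity of Laurent polynomials

$$K\bar\zeta(\alpha+ia\beta)+K^{-1}\zeta(\alpha-ia\beta)=2\zeta\bar\zeta .$$

Set $p_\pm=1\pm ia/z$. Up to $O(w)$,

$$\alpha\pm ia\beta=\frac{p_\pm}{2w},\qquad \bar\zeta=\frac{p_+}{2w}+M,\qquad \zeta=\frac{p_-}{2w}+M .$$

The coefficient of $w^{-2}$ gives $Kp_+=p_-$. That of $w^{-1}$ then gives $M(p_++p_-)=2M(p_++p_-)$. This is impossible, since $p_++p_-=2$.

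For $a\ne0$, Lemma 3.3 shows that the components of $\mathbf m(0)$ are non-zero constant multiples of radial integrals as in (4.1). Their phase is the one above with $z=0$, and their amplitudes are $w^{-1}$ and $r+A/\alpha$, both multiplied by $(1-\sigma^2w^2)^{-1/2}$. A linear relation would force $w(r+A/\alpha)$ to be constant at the saddle points. But it equals $1-2aL\epsilon^2(1+o(1))$, with $|L|\asymp\epsilon^{-3/2}$. ∎

**Corollary 4.3.** *Let $R_0>0$.*

*(i) A sequence $(\gamma_i)_{i\in\mathbb Z}$ with $|\gamma_i|\le R_0^i$ is zero if $\sum_j(m_j^+\gamma_{i+j}+m_j^-\bar\gamma_{i+j})=0$ for all $i$, $s$ and $L\in I$.*

*(ii) Let $a\neq0$ and $c_l=O(R_0^l)$. If $c$ annihilates the tori with $E=1$, $L\in I$ and frequency ratio close to 1, then $c_l=0$ for all large $l$.*

*Proof.* (i) Let $d(z)$ be the determinant formed by two of the vectors $(m^+,m^-)$, and let $\mathsf S$ be the shift. Cramer's rule gives $d(\mathsf S)\gamma=0$. By Lemma 4.2, finitely many such determinants $d_p$ have no common zero on $|z|=R_0$. So $1=\sum e_pd_p$ on this circle, with $e_p$ smooth. The Fourier series of $e_p$ converge absolutely, and hence $\gamma=0$.

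(ii) Put $\mathbf c_k=(\operatorname{Re}c_{k-2},\,i\operatorname{Im}c_{k-1})$. The relation of index $(k+s,k)$ involves only the $\mathbf c_{k+j}$ with $j\ge0$, and its limiting symbol is $\mathbf m$.

Suppose that infinitely many $\mathbf c_k$ are non-zero. Maximizing $|\mathbf c_k|(2R_0)^{-k}$ over tails, we find $k_p\to\infty$ such that $0\neq\mathbf c_{k_p}$ and $|\mathbf c_{k_p+j}|\le(2R_0)^j|\mathbf c_{k_p}|$ for $j\ge0$. A subsequence of $(\mathbf c_{k_p+j}/|\mathbf c_{k_p}|)_{j\geq0}$ converges to a non-zero one-sided sequence, which is annihilated by every $\mathbf m(\mathsf S)$.

Finitely many determinants of the vectors $\mathbf m$ have no common zero in $|z|\le3R_0$. They satisfy a Bézout identity with coefficients holomorphic in $|z|<3R_0$. As in (i), the limit sequence vanishes, a contradiction. ∎

### 4.2. The Kerr metric

**Proposition 4.4.** *Let $a\ne0$ and $c_l=O(R_0^l)$. Suppose that, for each rational ratio close to 1 and each $L\in I$, the sequence $c$ annihilates the corresponding tori for all $E\leq1$ close enough to 1. Then $c=0$.*

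*Proof.* Otherwise, by Corollary 4.3, there is a largest $N\ge3$ with $\mathbf c_N\ne0$. By Lemma 3.3,

$$\sum\operatorname{Re}(c_l\mathcal G_l)\simeq\mathfrak F(r)y^N+O(|y|^{N-1}),\qquad \mathfrak F=C_1Q_{N-2}+C_2R_{N-1},\quad (C_1,C_2)\ne0 .$$

Take $k$ large with $k\equiv N \pmod 2$, and put $n=k+1$. We use the relations of index $(jn,jk)$ with $j$ odd.

For $\mu>0$, the equation $\dot y^2=D(\Lambda^2-a^2\mu y^2)-L^2$ shows that $y$ is a multiple of the Jacobi function $\operatorname{cd}$, with modulus of order $\sqrt\mu$. Shift the $\varphi$-contour downwards, to distance 1 from the poles. As $\mu\to0$, the function $\sqrt\mu\,y$ tends there to a non-zero multiple of $t/(1+t^2)$, where $t$ is a multiple of $e^{i\varphi}$ with $|t|=e^{-1}$. The coefficient of $t^{jk}$ in $t^N(1+t^2)^{-N}$ is non-zero. Hence, at $E=1$,

$$\int_0^{2\pi}\mathfrak F(r(\psi))\,e^{ijn\psi}\,d\psi=0\qquad(j\text{ odd},\ L\in I).\tag{4.5}$$

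By (2.4), the set $\{\nu=1+1/k\}$ is a small real-analytic oval around the origin of the $(\epsilon_1,\epsilon_2)$-plane. The values $L\in I$ describe an arc of it. Since $aL/r^2=\epsilon_1\epsilon_2/x^2$, the function $\epsilon_1^{2-2N}\mathfrak F$ is analytic in $(\epsilon_1,\epsilon_2,1/x)$, and it equals

$$C\,x^{1-N}+C'\epsilon_1\epsilon_2\,x^{-1-N}+O(\epsilon_1^2),\qquad (C,C')\ne0 .$$

We continue (4.5) along the oval to the point where $\epsilon_1=0$ and $\epsilon_2>0$. It follows that (4.5) holds with $x^{-p}$ in place of $\mathfrak F$, where $p=N-1$ or $p=N+1$ and $x'^2=x^3-x^2+\epsilon_2^2$.

Regard $x$ as an elliptic function of $\varphi=\Lambda\lambda$, with real period $2\pi n/k$. Then we have proved that

$$\sum_{j=0}^{2n-1}(-1)^j\,x(\varphi+j\pi/k)^{-p}\equiv0 .$$

The function $x$ has two simple zeros, at $\omega_3\pm\varphi_0$, where $\omega_3$ is the imaginary half-period. If $x_-$ is the negative root of the cubic,

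$$\varphi_0=\int_{x_-}^0\frac{dx}{\sqrt{x^3-x^2+\epsilon_2^2}}=\frac\pi2-\epsilon_2+O(\epsilon_2^2),$$

and $\varphi_0$ is analytic in $\epsilon_2$. The poles in the sum can cancel only if $2\varphi_0\in(\pi/k)\mathbb Z$.

By (2.4), $k(\pi/2-\varphi_0)$ equals $\sqrt{16k/15}$ plus an analytic function of $k^{-1/2}$. This sequence is unbounded and its increments tend to zero. So it cannot belong to $(\pi/2)\mathbb Z$ for all large $k$ of a given parity. ∎

### 4.3. The Schwarzschild metric

**Proposition 4.5.** *Let $a=0$ and $|c|_\rho<\infty$, with $\rho=0.175/M$. If $c$ annihilates all resonant tori with $E=1$ and $L\in I$, then $c=0$.*

*Proof.* We omit the index $l$ on $F$, $S$ and $Q$. Formula (3.2) is now the even part of

$$X^2FS''-2XY(F'-2F/r)S'+Y^2(F''-2F'/r)S .$$

Along geodesics, $(\dot y^2-L^2)P_l''=2\ddot P_l+\kappa\Lambda^2P_l$. Moreover $(F''-2F'/r)'=(\kappa-2)(F'-2F/r)/\Delta$. Therefore, up to non-zero constants,

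$$\operatorname{Re}G_l\simeq\big[r^3(r+2M)Q''+2M\Lambda^2Q'\big]P_l(y),\qquad \operatorname{Im}G_l=\frac{rF'-2F}{r-2M}\,LP_l'(y).$$

By the addition theorem, the $k$-th harmonics of $P_l(y)$ and $LP_l'(y)$ are multiples of the associated Legendre function $P_l^k(L/\Lambda)$. The multiples are non-zero exactly when $l-k\ge0$ is even, respectively odd. The radial motion does not depend on $L$. So the relations extend analytically to $|L|<\Lambda$, and orthogonality separates the values of $l$.

We take $k=l$ for the real part and $k=l-1$ for the imaginary part. In the first case we subtract $2(\ddot Q+l^2\Lambda^2Q)$ from the radial factor, which does not change its resonant coefficients. We are left with

$$\mathfrak F^+=r^2\big(\kappa Q-2(r+2M)Q'\big)+2\Lambda^2\big(lQ-(r-2M)Q'\big),\qquad \mathfrak F^-=\frac{rF'-2F}{r-2M}.$$

Let $\mathfrak F$ be either function. It suffices to show that its $n$-th Fourier coefficient on the torus $\nu=n/k$ cannot vanish for all $n>k$. Assume that it does.

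The function $\mathfrak F$ is holomorphic on the Riemann sphere slit along $[0,2M]$. The radius $r$ is an even elliptic function of $\varphi=\Lambda\lambda$. Integrate $\mathfrak F(r)e^{ik\varphi}$ around a period rectangle. The vertical sides cancel and the horizontal sides vanish. The slit lifts to a segment centred at the imaginary half-period, where $r=0$, and by symmetry about this point we obtain

$$\mathcal I(\Lambda):=\frac1{2\pi i}\oint_{[0,2M]}\mathfrak F\,d\mathcal C=0,\qquad \mathcal C(r)=\cos\Big(k\Lambda\int_0^r\frac{dr}{\sqrt R}\Big).$$

Here $R=r\big(2Mr^2+\Lambda^2(2M-r)\big)$. So $\mathcal C$ is holomorphic near $[0,2M]$, and $\mathcal I$ is real-analytic for $\Lambda>0$. The resonances accumulate at $\Lambda=4M$, and hence $\mathcal I\equiv0$.

We now let $\Lambda\to\infty$. Write $\mathfrak F=\mathcal A(r)\log\frac{r-2M}r+\mathcal B(r)$, where $\mathcal A$ is a polynomial and $\mathcal B$ is rational. The function $\mathcal B$ has a simple pole at $2M$, with residue $B_0$. Let $r_3=2M+8M^3\Lambda^{-2}+\dots$ be the first positive root of $R$. Then

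$$\mathcal I=-\int_0^{r_3}\mathcal A\,d\mathcal C+\operatorname{Res}_0(\mathcal B\,\mathcal C')+\int_{2M}^{r_3}\mathcal A\,d\mathcal C+B_0\,\mathcal C'(2M).$$

The first two terms are meromorphic in $\Lambda^{-2}$ at $0$. For the first, this is seen from the substitution $r=r_3(1-\cos t)/2$. Near $r_3$,

$$\mathcal C=\cos(k\pi\nu)\cos\Psi+\sin(k\pi\nu)\sin\Psi,\qquad \Psi=k\Lambda\int_r^{r_3}\frac{dr}{\sqrt R}.$$

Both $\cos\Psi$ and $\sin\Psi/\sqrt{r_3-r}$ are analytic in $(r,\Lambda^{-2})$, whereas $\sqrt{r_3-2M}$ is odd in $1/\Lambda$. So the part of $\mathcal I$ which is odd in $1/\Lambda$ equals

$$-\sin(k\pi\nu)\,\sin\Psi(2M)\Big(\mathcal A(2M)+\frac{B_0\Lambda^2}{16M^3}+o(\Lambda^2)\Big).\tag{4.6}$$

For $\mathfrak F^-$, the function $\mathcal A$ does not depend on $\Lambda$, and $B_0=-\kappa F(2M)\ne0$. For $\mathfrak F^+$, write $Q=-C\log(r-2M)+O(1)$, with $C\ne0$. Then $\mathcal A(2M)=-2Cl\Lambda^2+O(1)$ and $B_0=32M^3C$, so the bracket in (4.6) is $2C(1-l)\Lambda^2+o(\Lambda^2)$. In both cases (4.6) is non-zero for large $\Lambda$, a contradiction. ∎

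## 5. Proof of the main result

*Proof of Theorem 2.4.* For a Kerr metric $V=0$, and all the resonances in question survive.

Suppose that the converse fails. Then there are non-Kerr vacuum ends $g_p$, which are $\varepsilon_p$-close to Kerr with $\varepsilon_p\to0$, and for which all resonances in $(1,\nu_0)$ survive. In case (ii) we may let $\nu_0\to\infty$ with $p$. We then take $\varepsilon_p$ so small, depending on $J_0$, that the left-hand side of (2.5) tends to zero.

After normalization, the parameters of $g_p$ tend to $(M,a)$. Their axis data $\vartheta^p$ are non-zero and satisfy $[\vartheta^p]_{\rho_0}\to0$. Let $c^p$ be the coefficients in (3.3).

Put $\rho=\rho_0/2$ in case (i) and $\rho=0.175/M$ in case (ii). The relevant tori lie in $\{w<\rho\}$, by the choice of $J_0$. Choose $\rho<\rho_1<\rho_2$ with $\rho_2^2<\rho\rho_0$, and set $\eta_p=|c^p|_\rho>0$. By Lemma 3.2,

$$[\vartheta^p]_{\rho_1}^2\le C|c^p|_{\rho_2}^2\le C|c^p|_\rho\,|c^p|_{\rho_2^2/\rho}=o(\eta_p).\tag{5.1}$$

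Let $l_p$ be an index with $|c^p_{l_p}|\rho^{l_p}=\eta_p$.

Suppose first that $l_p\to\infty$ along a subsequence. We may assume that the limits

$$\gamma_i=\lim_{p\to\infty}c^p_{l_p+i}\,\rho^{l_p}/\eta_p\qquad(i\in\mathbb Z)$$

exist. They satisfy $|\gamma_i|\le\rho^{-i}$ and $|\gamma_0|=1$. Fix $s$, $L$ and $i$, and put $k=l_p+i$. Lemmas 3.2, 3.4(ii) and 4.1, together with (5.1), give

$$\sum_j\big(m^+_{k,j}c^p_{k+j}+m^-_{k,j}\bar c^p_{k+j}\big)=o(\eta_p)\rho^{-k}.$$

In the limit, $\gamma$ satisfies the equations of Corollary 4.3(i). Hence $\gamma=0$, a contradiction.

So $l_p$ is bounded. A subsequence of $c^p/\eta_p$ then converges termwise to a sequence $c\ne0$ with $|c|_\rho\le1$. By Lemma 3.4(i), (5.1) and dominated convergence, $c$ annihilates the tori of every resonance in $(1,\nu_0)$ in case (i), and of every resonance in case (ii). This holds for all $L\in I$ and all $E\le1$ close enough to 1. It contradicts Proposition 4.4 if $a\ne0$, and Proposition 4.5 if $a=0$. ∎
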